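# ON GOLDFELD'S CONJECTURE FOR FUNCTION FIELDS OF CHARACTERISTIC TWO

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that almost all quadratic twists of a non-isotrivial elliptic curve over a global function field of characteristic 2 have analytic rank 0 or 1, and therefore satisfy the conjecture of Birch and Swinnerton-Dyer. The field of constants is fixed and arbitrary. The statement on analytic ranks is proved for non-isotrivial, ordinary, principally polarized abelian varieties of any dimension whose points of order 2 have full monodromy.

## 0. Introduction

In 1979 Goldfeld [6] conjectured that the analytic ranks of the quadratic twists of an elliptic curve over $\mathbf Q$ have mean $1/2$. The parity of the rank is fixed by the root number, so the substance of the conjecture is that the rank is almost always as small as its parity allows. This "minimalist" form is the appropriate one over a general global field, where the two root numbers need not be equally frequent (compare [12]).

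Over $\mathbf Q$, Smith [22] proved the corresponding statement for $2^\infty$-Selmer coranks, and a proof of the analytic statement has been announced in [18]. Over function fields, Katz [11] treated the limit in which the field of constants grows, and Ellenberg and Landesman [4] studied Selmer groups when that field is large. For a fixed field of constants there are results on moments [1] and on prime Selmer groups [19]. Density-one non-vanishing of quadratic Dirichlet $L$-functions was proved recently by Koymans, Pagano and Shusterman [13], and in greater generality by Shen [21]. These results on quadratic twists over function fields all concern odd characteristic.

Here we prove the conjecture in characteristic 2, for every non-isotrivial elliptic curve over every global function field. The proof uses neither modularity nor a converse theorem, and it applies equally to sufficiently general ordinary abelian varieties. Isotrivial varieties are not covered.

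The conjecture and the results are stated in §1 (see Theorem 1.2.1 and Corollary 1.2.2). In §2 we prove an equidistribution criterion for the values of an element of a 2-adic group ring. §3 describes a typical conductor. In §4 we present the Selmer groups of all twists of a given conductor by one matrix over a group ring, and compute its quadratic terms. §5 studies this matrix modulo 4. In §6 we exclude first a kernel of rank two, and then a Frobenius Jordan block. The passage from densities to means is carried out in the Appendix.

The plan of lifting Selmer classes to higher powers of 2 and taking differences over cubes of twists is Smith's [22]. Repeated Cauchy–Schwarz is used for this purpose in [13], and pairs of independent classes are tested against each other in [21]. In characteristic 2 the characters of bounded conductor form a large vector space, and we take the differences inside that space. Lemma 2.1 is a variant of the principle of Tao and Ziegler [23] that a root of a polynomial of high rank has high rank. Group rings of this kind appear in non-vanishing problems in [14]. The complexes of §4 follow Nekovář [17], with Greenberg's local conditions at the ramified places.

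## 1. Notation and statements

### 1.1. QUADRATIC CHARACTERS

Let $k$ be the function field of a smooth, projective, geometrically connected curve $X/\mathbf F_q$ of genus $g_X$, with $q$ even. Cohomology is flat cohomology. Quadratic characters are written additively, and $[\chi,g)_v\in\mathbf F_2$ is the local symbol of $\chi$ and $g\in k_v^\times$. We put
$$Z_v=k_v^\times/k_v^{\times2}(1+\mathfrak p_v^2).$$
Its dual $Z_v^\vee$ is the group of local quadratic characters of conductor at most 2.

The conductor of a quadratic character has the form $2\mathfrak m$. Let $V(\mathfrak m)$ be the group of characters of conductor at most $2\mathfrak m$, and let $\mathcal F(n)$ be the set of characters whose conductor has degree $2n$.

**Remark 1.** If $g$ is not a square in a function field, then $dg/g\neq0$. This form has only simple poles, at the places where $g$ has odd order. It vanishes at every $v$ at which $g$ is trivial in $Z_v$, and to order at least $m$ if $g\in k_v^{\times 2}(1+\mathfrak p_v^{2m})$.

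Remark 1 and class field theory give $|V(\mathfrak m)|=2q^{\deg\mathfrak m}$ for $\deg\mathfrak m>2g_X-2$. Möbius inversion then gives $|\mathcal F(n)|\asymp q^{2n}$.

### 1.2. THE CONJECTURE

For an abelian variety $A/k$ put $r_{\rm an}(A)=\operatorname{ord}_{s=1}L(A,s)$. Define $r_{\min}(A)\in\{0,1\}$ by requiring the root number to be $(-1)^{r_{\min}(A)}$.

**Conjecture (Goldfeld, minimalist form).** *For a non-isotrivial elliptic curve $A/k$,*
$$\lim_{n\to\infty}\frac1{|\mathcal F(n)|}\sum_{\chi\in\mathcal F(n)}\bigl(r_{\rm an}(A^\chi)-r_{\min}(A^\chi)\bigr)=0.\tag{1}$$

Let $d=\dim A$ and $W=A[2](\bar k)$. We work under the following hypotheses.

$$\text{(H)}\quad\begin{cases}A\text{ is principally polarized, ordinary and not isotrivial.}\\ \text{The absolute Galois group of }k\bar{\mathbf F}_q\text{ maps onto }\mathrm{GL}(W)\simeq \mathrm{GL}_d(\mathbf F_2).\end{cases}$$

Every non-isotrivial elliptic curve satisfies (H). The ordinary locus of the moduli space has full monodromy in every dimension [5, Chapter V], so (H) describes the general case.

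**Theorem 1.2.1.** *If $A$ satisfies* (H), *then* (1) *holds. In particular $r_{\rm an}(A^\chi)\le1$ for a proportion of $\chi\in\mathcal F(n)$ which tends to 1.*

**Corollary 1.2.2.** *Suppose that $A$ satisfies* (H).

1. *If $d=1$, the full conjecture of Birch and Swinnerton-Dyer holds for almost all $A^\chi$. For any $d$, it holds for all twists of root number $+1$ outside a set of density zero.*
2. *Suppose that the conductor of $A$ is not twice a divisor. Among the $\chi$ unramified at the bad places of $A$, the analytic ranks 0 and 1 each have density $1/2$, and the mean analytic rank is $1/2$.*

### 1.3. RESULTS USED

**(a)** We use local duality for finite group schemes and abelian varieties, and the Poitou–Tate sequence, with no restriction on the order ([16, Chapter III], [2], [3]). In particular, the local Kummer images are their own orthogonal complements. For Cartier dual finite flat group schemes over an open $Y\subsetneq X$, the images of the two groups $H^1(Y,\cdot)$ in $\bigoplus_{v\notin Y}H^1(k_v,\cdot)$ are exact annihilators of each other.

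**(b)** The number $r_{\rm an}(A)$ is the algebraic multiplicity of the eigenvalue 1 of Frobenius on the rational Tate module of $\mathrm{Sel}_{2^\infty}(A/k\bar{\mathbf F}_q)$. This is the crystalline description of Kato and Trihan [10, §§2–3], applied over the constant extensions of $k$; see also [24]. Moreover $\operatorname{rank}A(k)\le r_{\rm an}(A)$, and equality implies the full conjecture of Birch and Swinnerton-Dyer [10].

**(c)** That conjecture holds for elliptic curves of analytic rank one over function fields of any characteristic (Qiu [20]). This is used only in Corollary 1.2.2(1).

**(d)** Let $T$ be an $l$-linear form over $\mathbf F_2$ with $\mathbf E(-1)^T\ge2^{-a}$, where $a\ge1$. Then $T$ is a sum of $O_l(a^{O_l(1)})$ products of two multilinear forms in complementary, non-empty sets of variables (Janzer [9], Milićević [15]).

## 2. Values of elements of a group ring

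Let $G$ be an elementary abelian 2-group, and let $V=\mathrm{Hom}(G,\mathbf F_2)$. For $\theta=\sum\theta_\gamma\gamma\in\mathbf Z_2[G]$ put
$$\theta(\chi)=\sum_\gamma\theta_\gamma(-1)^{\chi(\gamma)},\qquad \theta^{[l]}(h_1,\dots,h_l)=\sum_\gamma\theta_\gamma h_1(\gamma)\cdots h_l(\gamma)\in\mathbf F_2 .$$
The $l$-linear form $\theta^{[l]}$ on $V$ depends only on $\theta$ modulo 2. Let $e$ be the standard character of $\mathbf Q_2/\mathbf Z_2$.

**Lemma 2.1.** *For $l\ge2$ there is $c>0$ with the following property. If $\theta^{[2]}$ has rank at least $\varrho$, and $\varrho$ is large in terms of $l$, then*
$$\bigl|\mathbf E_\chi\, e(\theta(\chi)/2^{l+1})\bigr|\le2^{-\varrho^c}.$$

**Proof.** The difference in the direction $h$ multiplies $(-1)^{\chi(\gamma)}$ by $0$ or $-2$, according as $h(\gamma)$ is 0 or 1. The $l$-fold difference of $\theta(\chi)/2^{l+1}$ is therefore $\theta^{[l]}/2$ modulo $\mathbf Z_2$. By Cauchy–Schwarz, the $2^l$-th power of the left side is at most $\mathbf E(-1)^{\theta^{[l]}}$.

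Suppose that $\theta^{[l]}=\sum_{i=1}^bP_iP_i'$ as in §1.3(d), where $P_i$ is the factor not involving the last variable. We have $\theta^{[l]}(h,\dots,h,h')=\theta^{[2]}(h,h')$. Hence every common zero of the polynomials $P_i(h,\dots,h)$ lies in the radical of $\theta^{[2]}$. They vanish at 0, so by Warning's second theorem their common zeros have density at least $2^{-b(l-1)}$. Thus $b\ge\varrho/(l-1)$, and §1.3(d) gives the bound. $\square$

**Corollary 2.2.** *Fix $\ell\ge2$ and $m\ge1$. Given $N_1,\dots,N_a\in\mathbf Z_2[G]$, call the fibres of $\chi\mapsto(N_i(\chi)\bmod2^\ell)_i$ cells. Let $\mathcal B\subset V$. Suppose that for each cell meeting $\mathcal B$ there is a $\theta$, with $\operatorname{rank}\theta^{[2]}\ge\varrho$, which is constant modulo $2^{\ell+m}$ on the part of $\mathcal B$ in that cell. Then, for large $\varrho$ and some $c=c(\ell,m)>0$,*
$$|\mathcal B|/|V|\le2^{-m}+2^{a\ell-\varrho^c}.$$

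**Proof.** Detect the congruence $\theta(\chi)\equiv b$ by averaging $e(i(\theta(\chi)-b)/2^{\ell+m})$ over $i$ modulo $2^{\ell+m}$. The terms with $2^m\mid i$ contribute at most $2^{-m}$ times the density of the cell.

The indicator function of the cell is an average of functions $\zeta\, e(\theta'(\chi)/2^\ell)$, with $|\zeta|=1$ and $\theta'\in\mathbf Z_2[G]$. So each remaining term is an average of sums as in Lemma 2.1, with $l\ge\ell$, for elements congruent to $\theta$ modulo 2. There are at most $2^{a\ell}$ cells. $\square$

## 3. Typical conductors

### 3.1. PRELIMINARY REDUCTIONS

From now on $A$ satisfies (H). Let $M=W^\vee\otimes\mu_2$ be the kernel of Frobenius on $A$, and let $\kappa$ be the class of
$$0\longrightarrow M\longrightarrow A[2]\longrightarrow W\longrightarrow0 .$$
If this sequence splits over $k$, then $A$ is the Frobenius twist of the principally polarized variety $A/W$. This cannot happen indefinitely, because the moduli point of $A$ is not constant. After an isogeny we may therefore assume that $\kappa\ne0$.

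Fix a finite set $S$ of places which contains those of bad or non-ordinary reduction and satisfies $\mathrm{Pic}(X\smallsetminus S)=0$. Fix an effective divisor $\mathfrak m_0$ supported on $S$. Let $\Omega_n$ be the set of pairs $(D,\xi)$, where $D$ is a reduced divisor of degree $n$ prime to $S$ and $\xi\in V(\mathfrak m_0+D)$. We give $\Omega_n$ the uniform measure.

**Theorem 3.1.1.** *The probability that $\xi$ is ramified at every place of $D$ and that $r_{\rm an}(A^\xi)\ge2$ tends to 0.*

This implies the density statement in Theorem 1.2.1. Indeed, take $S$ large and let $\mathfrak m_0$ run through a large finite set. Then all but an arbitrarily small proportion of the effective divisors of a given degree have the form $\mathfrak m_0+D$, and the counts of §1.1 apply.

The rest of §§3–6 proves Theorem 3.1.1. Implied constants may depend on $A$, $S$, $\mathfrak m_0$ and, unless stated otherwise, on the integer $J$ introduced in §4.

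### 3.2. THE PLACES OF $D$

Put $r=\lfloor\exp\sqrt{\log n}\rfloor$. A place of $D$ is *large* if its degree is at least $2r$, and *small* otherwise. Let $t$ be the number of places of $D$, and $t_0$ the number of small ones. Put $k'=k(W)$ and
$$Y=X\smallsetminus(S\cup D),\qquad\Gamma=H^1(Y,M),\qquad\Gamma^w=H^1(Y\cup\{w\},M),\qquad W_w=H^0(k_w,W).$$
For $g\in H^1(k_w,M)$ and $\sigma\in W_w$, evaluation gives $g(\sigma)\in k_w^\times/k_w^{\times2}$.

By the localization sequence, the valuation map $\Gamma\to\bigoplus_{w\in D}H^0(k_w,W^\vee)$ has bounded kernel and cokernel. Thus
$$|\Gamma|\asymp\prod_{w\in D}|W_w|,\qquad[\Gamma:\Gamma^w]=O(1).\tag{2}$$
Since $M(k')=0$ and $W$ is absolutely simple, the map $\Gamma\otimes W\to k'^\times/k'^{\times2}$ is injective.

A *lift of $g$ along $\chi$* is a lift to the cohomology of $M\otimes\mathbf F_2[\varepsilon]$, where $\varepsilon^2=0$ and Galois acts on $\mathbf F_2[\varepsilon]$ by $1+\varepsilon\chi$. If $\chi$ is split at $w$, the restriction of the lift to $k_w$ has the form $g+\varepsilon g'_w$.

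**Lemma 3.2.1.** *With probability tending to 1, the divisor $D$ has the following properties.*

**(D1)** *We have $t\le2\log n$ and $t_0\le(\log n)^{2/3}$. There is a large place $w_0$ whose Frobenius permutes $W\smallsetminus\{0\}$ transitively. The number $t_1$ of other large places which have odd degree and split in $k'$ satisfies $t_1\gg\log n$.*

**(D2)** *For large $w$, the maps $\mathcal O(Y)^\times/2\to Z_w$ and $\Gamma^w\otimes W_w\to Z_w$ are injective.*

**(D3)** *For large $w\ne w_0$ there is a space $V'$ of dimension at least $r-1$, consisting of characters in $V(w_0)$ which are split at the other places of $S\cup D$, with the following property. Each $g\in\Gamma^w$ has a lift along each $\chi\in V'$, with $g'_w$ bilinear in $(g,\chi)$. For $\chi\ne0$, the map $\Gamma^w\otimes W_w\to Z_w$ given by $g\otimes\sigma\mapsto g'_w(\sigma)$ is injective.*

**Proof.** (D1) follows from Chebotarev's theorem and the Turán–Kubilius inequality.

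We prove (D3) for every ordered pair $(w,w_0)$ of large places. Fix $D-w$ and $w_0$. Consider the characters in $V(w_0)$ which are split at the other places of $S\cup(D-w)$, and along which all of $\Gamma^w$ lifts over $Y\cup\{w\}$. They are defined by $O(t^2)$ linear conditions which do not involve $w$. Choose a subspace $V''$ of dimension $r$. Choose the lifts bilinearly, by lifting a basis of $\Gamma^w$ to the square-zero algebra $\mathbf F_2\oplus V''^\vee$.

Let $0\neq\chi\in V''$ and $0\ne\Xi\in\Gamma^w\otimes W$. Let $K/k'$ be the quadratic extension cut out by $\chi$. The $\varepsilon$-component of the lift of $\Xi$ is a class $f\in K^\times/K^{\times2}$. The quotient of $f$ by its conjugate is the image of $\Xi$, so $f$ is not a square. By Remark 1, it is trivial in $Z_{\tilde w}$ for only $O(n)$ places $\tilde w$ of $K$.

Thus at most $2^{r+O(t)}n$ places $w$ must be avoided. For any other $w$ we take for $V'$ the part of $V''$ which is split at $w$. There are $O(q^{n-i})$ divisors $D-w$ with $\deg w=i$. The probability of failure is therefore
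$$\ll\sum_{i\ge2r}q^{-i}\,2^{r+O(t)}n=o(1).$$
The same argument, without the lifts, proves (D2). An element of odd order at $w$ is automatically non-trivial in $Z_w$. $\square$

We fix $w_0$ and put $D^*=D-w_0$. The $t_1$ places counted in (D1) will be called *split*. Let $V$ be the group of characters in $V(D)$ which are trivial at all places of $S$.

**Remark 1.** On each coset of $V$, the local components $\xi_w\in Z_w^\vee$, for $w\in D^*$, are independent and uniformly distributed. Indeed, local characters at $S\cup D$ come from $H^1(Y,\mathbf F_2)$ exactly when together they annihilate $\mathcal O(Y)^\times$. By (D2), this can always be arranged by the choice of the component at $w_0$.

### 3.3. ADMISSIBLE CHARACTERS

Let $\delta_w:W_w\to H^1(k_w,W)$ be the connecting map for the étale quotient of $A^\xi[4]$. It is the sum of $\sigma\mapsto\sigma\xi_w$ and a map with unramified values which does not depend on $\xi$. Using the local pairing, put
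$$\lambda_w(g,\sigma)=(g,\delta_w\sigma)_w=[\xi,g(\sigma))_w+(\text{a term independent of }\xi).\tag{3}$$

Fix finite subgroups $\Psi_s\subset H^1(k_s,W)$ for $s\in S$. We call $\xi$ *admissible* if it is ramified at all places of $D$ and satisfies the following condition.

**(D4)** No non-zero $\psi\in H^1(Y,W)$ has $\psi_s\in\Psi_s$ for $s\in S$, $\psi_w\in\delta_w(W_w)$ for small $w$, and $\psi_w=0$ for large $w$.

This condition involves only $D$ and the components $\xi_w$ at small places.

**Lemma 3.3.1.** *Condition* (D4) *holds with probability tending to 1.*

**Proof.** Fix the small places and the $\xi_w$ at those places. This leaves $2^{O(t_0)}=n^{o(1)}$ candidates $\psi$.

A non-zero $\psi$ defines an affine Galois action on $W$ without a fixed point. Some element acts without a fixed point. Otherwise, an element whose linear part is transitive on $W\smallsetminus\{0\}$ would fix one point and permute the others transitively. The action would then be transitive, contrary to Jordan's theorem.

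The extension cut out by this action has bounded degree and genus $O(t_0r+1)$. By Chebotarev's theorem there is therefore $c>0$ such that
$$\prod_{2r\le\deg w\le n,\ \psi_w=0}(1+q^{-\deg w})\ll n^{1-c}.$$
Let $a(i)$ count the reduced divisors of degree $i$ composed of these places. Removing one place gives $i\,a(i)\ll\sum_{i'<i}q^{i-i'}a(i')$. Hence $a(i)\ll q^in^{-c}$ for $n/2\le i\le n$.

The sum of $q^{-\deg D_0}$ over the possible small parts $D_0$ is $O(r)$. By Remark 1, §3.2, condition (D4) fails with probability at most $n^{-c+o(1)}+o(1)$. $\square$

## 4. The Selmer complexes

### 4.1. DEFINITIONS

Fix $D$ satisfying (D1)–(D3), and a coset $\xi_0+V$. We write $\xi=\xi_0+\chi$. Let $G$ be the dual of $V$, and put
$$\Lambda=\mathbf Z_2[u]/(u^2),\qquad R=\Lambda[G].$$
Let $\iota$ be the involution of $R$ which fixes $G$ and sends $u$ to $-u$. Galois acts on $\Lambda$ through $(1+u)^{\deg}$. It acts on $R$ through the product of this character and the tautological character with values in $G$. The latter is trivial at the places of $S$.

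Fix an integer $J\ge1$. For $0\le j\le J$, let $A_j$ be the $j$-th Frobenius twist of $A^{\xi_0}$. Over $Y$, its Tate module $T$, viewed as a system of finite flat group schemes, has a connected–étale sequence
$$0\longrightarrow T^+\longrightarrow T\longrightarrow T^-\longrightarrow0 .$$
Frobenius $\mathsf F:A_j\to A_{j+1}$ is an isomorphism on $T^-$, and Verschiebung $\mathsf V$ is an isomorphism on $T^+$. So for every $j$ the reductions of $T^+$ and $T^-$ modulo 2 are $M$ and $W$. The extension class modulo 2 is $\kappa_0=\kappa$ for $j=0$, and $\kappa_j=0$ for $j>0$.

All complexes are 2-adically completed. The local conditions at $s\in S$ and $w\in D$ are $U_s\otimes_\Lambda R$ and $U_w$, where
$$U_s=R\Gamma\bigl(k_s^{\rm nr}/k_s,\ A_j(k_s^{\rm nr})\otimes\Lambda\bigr)[-1],\qquad U_w=R\Gamma(k_w,T^+\otimes R).$$
The Kummer map sends $U_s$ to $R\Gamma(k_s,T\otimes\Lambda)$. Only finitely many $U_s$ occur, since $\xi_0|_{k_s}$ has bounded conductor. We define three complexes.

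- $C=C_j$ is the homotopy fibre product of $R\Gamma(Y,T\otimes R)$ and these local conditions over $\bigoplus_{v\in S\cup D}R\Gamma(k_v,T\otimes R)$.
- $C^-$ is the fibre of $R\Gamma(Y,T^-\otimes R)\to\bigoplus_{w\in D}R\Gamma(k_w,T^-\otimes R)$.
- $C^+$ is the fibre of the natural map $C\to C^-$. It is $R\Gamma(Y,T^+\otimes R)$ with induced local conditions at $S$.

These constructions commute with derived change of the ring $R$. A bar denotes the derived tensor product with the residue field $\mathbf F_2$.

**Lemma 4.1.1.**

1. *The map $H^i(\bar U_s)\to H^i(k_s,A_j[2])$ is bijective for $i=0$. For $i=1$ it is injective, and its image contains the Kummer image.*
2. *If $B$ is a finite $\Lambda$-algebra, free over $\mathbf Z/2^a$, then $H^1(U_s\otimes^{\mathbf L} B)$ has finite image in $H^1(k_s,T^-\otimes B)$.*
3. *Let $H_j\subset H^1(k_s,M)$ be the inverse image of $H^1(\bar U_s)$. Its index is finite, and for some $s\in S$ it tends to infinity with $j$.*

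**Proof.** (1) The Kummer sequence identifies $H^1(\bar U_s)$ with the classes whose image in $H^1(k_s,A_j)$ is unramified.

(2) Pass to a finite unramified extension $L$ whose Galois group acts trivially on $B$. Restriction has finite kernel. Over $L$, the Kummer classes have finite index in the local condition. Their image is $B\otimes A_j(L)/\mathsf V^aA_{j+a}(L)$. This is finite, because $\mathsf V$ is étale and $A_j(L)$ is compact.

(3) By local duality, the annihilator of $H_j$ is contained in the image of the Kummer classes in $H^1(k_s,W)$. It is finite by (2).

Since $A$ is not isotrivial, the Hodge bundle of a semistable model has positive degree [5, Chapter V]. The Hasse invariant therefore vanishes above some $s\in S$. Let $L/k_s$ be a finite separable extension over which $A_0$ is semistable and $W$ is constant, and let $\mathcal A$ be the semi-abelian model. The Cartier dual of $\ker(\mathsf F|\mathcal A)$ is not étale. So some non-zero $\sigma\in W$ defines a homomorphism $\ker(\mathsf F|\mathcal A)\to\mu_2$ which is trivial modulo $\mathfrak p_L$. Its $j$-th Frobenius twist is trivial modulo $\mathfrak p_L^{2^j}$.

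Over $L^{\rm nr}$, every $g\in H_j$ is the $\mathsf F$-Kummer class of a point of $A_{j+1}$. The component group has at most $d$ generators. So, on a subgroup of $H_j$ of index at most $2^d$, the point can be taken in the identity component. On this subgroup, $g(\sigma)$ is a square times a unit congruent to 1 modulo $\mathfrak p_L^{2^j}$.

On the other hand, $g\mapsto g(\sigma)$ has infinite image on $H^1(k_s,M)$. Indeed, let $W'$ be the $\mathrm{Gal}(k_s^{\rm sep}/k_s)$-module generated by $\sigma$. Then $H^1(k_s,M)$ maps with finite cokernel to the infinite group $H^1(k_s,W'^\vee\otimes\mu_2)$, on which evaluation at $\sigma$ is injective. The assertion follows. $\square$

Put $B_0=(\mathbf Z/4)[\nu]/(\nu^2)$, with $u=2\nu$. We take the groups $\Psi_s$ large enough to contain, for all $j\le J$, the following finitely many classes:

- the image of $H^1(\bar U_s)$ in $H^1(k_s,W)$;
- for $B=\mathbf Z/4$ and $B=B_0$, the components of those classes in $H^1(k_s,W)\otimes B/2$ which multiplication by 2 sends into the image in Lemma 4.1.1(2).

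We may assume that our coset contains an admissible character.

The cone of $\bar U_w\to R\Gamma(k_w,A_j[2])$ is $R\Gamma(k_w,W)$. This gives boundary maps $e_w:W_w\to H^1(\bar C)$. For $x\in H^1(\bar C)$, let $x_w\in H^1(k_w,M)$ be its component at $w$.

**Lemma 4.1.2.** *Each $x\in H^1(\bar C)$ can be written uniquely as*
$$x=x^++\sum_{w\in D^*}e_w(\tau_w(x)),\qquad x^+\in H^1(\bar C^+).$$
*Let $g(x)\in\Gamma$ be the image of $x^+$. The map $x\mapsto(g(x),\tau(x))$ is injective, and*
$$x_w=g(x)+\kappa_j\tau_w(x).\tag{4}$$
*The cohomology of $\bar C$ lies in degrees 1 and 2, and has dimension $O(t)$.*

**Proof.** The image of $x$ in $H^1(Y,W)$ is trivial at $D$ and lies in $\Psi_s$ at $S$. It vanishes by (D4). The map $H^0(Y,W)\to W_{w_0}$ is bijective; both groups are zero if $d>1$. So the image of $x$ in $H^1(\bar C^-)$ is the boundary of a unique $\tau\in\bigoplus_{D^*}W_w$. As $H^0(\bar C^-)=0$, the decomposition follows, and so does (4).

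If $g(x)=0$ and $\tau(x)=0$, then $x$ dies when the conditions at $S$ are dropped. By Lemma 4.1.1(1), $x=0$.

A non-zero rational point of $A_j[2]$ has non-zero image in $W$. This gives $H^0(\bar C)=0$, and by duality $H^3(\bar C)=0$. The groups $H^2(Y,A_j[2])$ and $\bigoplus H^2(\bar U_v)$ have dimension $O(t)$. By Poitou–Tate, the rest of $H^2(\bar C)$ is dual to a group of global classes which are Kummer at $S$ and come from $M$ at $D$. By (D4), these classes come from $\Gamma$. $\square$

### 4.2. A MATRIX AND A PAIRING

Let $\Phi_s$ be the 2-part of the component group of $A_j$ at $s$. Let $Q$ be a fixed finite free $\Lambda$-complex, in degrees 0 to 2, which represents
$$\bigoplus_{s\in S}R\Gamma(k_s^{\rm nr}/k_s,\Phi_s\otimes\Lambda)[-1].$$
Its cohomology is finite, and there is a natural map $C\to Q\otimes_\Lambda R$. Sesquilinear forms below are $\iota$-linear in the second variable.

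**Proposition 4.2.1.** *The complex $C$ is represented by a matrix $N:R^a\to R^{a'}$, in degrees 1 and 2, with $a,a'=O(t)$. The degree one part $\pi$ of $C\to Q\otimes R$ is defined over $\Lambda$. There are $R$-valued sesquilinear forms $p,p',\eta$, and sesquilinear forms $\varphi,\omega$ on $Q^1$ defined over $\Lambda$, such that $\mathfrak b(x,y)=p(x,Ny)$ satisfies*
$$\mathfrak b(x,y)=p'(Nx,y)+\varphi(\pi x,\pi y),\tag{5}$$
$$\mathfrak b(x,y)+\iota\,\mathfrak b(y,x)=\eta(Nx,Ny)+\omega(\pi x,\pi y).\tag{6}$$
*The form $\varphi$ vanishes on pairs of cocycles of $Q[1/2]$, and also on pairs of cocycles of $Q/uQ$.*

**Proof.** By Lemma 4.1.2 and Nakayama's lemma, $C$ has a free model $N_1:C^1\to C^2$ of size $O(t)$. Let $f$ be a chain map from this model to $Q\otimes R$ which represents the natural map. Add $Q^1\otimes R$ in both degrees, with differential $(x,b)\mapsto(N_1x,\,b-fx)$. The map to $Q\otimes R$ is then given by $(x,b)\mapsto b$ and $(c,b')\mapsto fc+db'$. This proves the first two assertions.

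The Weil pairing gives a skew-Hermitian form on each $R\Gamma(k_v,T\otimes R)$, with values in $R[-2]$. The trace $R\Gamma_c(Y,R(1))\to R[-3]$ provides a null-homotopy of the sum of these forms on $R\Gamma(Y,T\otimes R)$.

On $U_w$ the local form is zero, since $T^+$ is isotropic. On $U_s$ it is induced by the Poincaré biextension followed by the valuation. By Grothendieck [7, §1.2], the resulting biextension by $\mathbf Z$ comes from the component groups. It has no automorphisms, so this identification respects the symmetry.

We obtain a skew-Hermitian form $Q\otimes Q^\iota\to\Lambda[-2]$ whose pullback to $C$ is null-homotopic as a skew-Hermitian form. Let $\varphi$ be its component of bidegree $(1,1)$. Let $p$ and $p'$ be the components of the homotopy of bidegrees $(1,2)$ and $(2,1)$. With a suitable sign for $\varphi$, the homotopy identity is (5). Compatibility with the symmetry reads
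$$p(x,c)+\iota\,p'(c,x)=\eta(Nx,c)+\varphi_1(\pi x,c^Q),$$
where $c^Q$ is the image of $c$ and $\varphi_1$ is defined over $\Lambda$. Taking $c=Ny$ gives (6).

The last assertion holds because $\varphi$ is part of a chain map, and $Q$ and $Q/uQ$ are rationally acyclic. $\square$

We write $N=N_0+uN'$ and $\mathfrak b=\mathfrak b_0+u\mathfrak b'$, and similarly for $\eta$ and $\omega$. The coefficients lie in $\mathbf Z_2[G]$, and so can be evaluated at $\chi$. The vectors to which we apply them will be constant, that is, independent of $\chi$.

**Lemma 4.2.2.** *If $r_{\rm an}(A^\xi)\ge2$, then for each $j$ the kernel of $N(\chi)$ on $\Lambda[1/2]^a$ has dimension at least 2 over $\mathbf Q_2$.*

**Proof.** Let $\mathcal S$ be the rational Tate module in §1.3(b) for $A_j^\chi$. The Frobenius invariants of $\mathcal S\otimes\Lambda$ are isomorphic to the kernel of $(\mathrm{Frob}-1)^2$ on $\mathcal S$. They therefore have dimension at least 2. By Hochschild–Serre they lift to classes on $Y$.

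These classes satisfy the local conditions rationally. At $s\in S$ this holds because they are Kummer over $k_s^{\rm nr}$. At $w\in D$, pass to the maximal unramified extension of $k_w(\xi)$. There the variety has good ordinary reduction, so Kummer classes have zero image in the cohomology of $T^-$. The kernel of this restriction is torsion, because the Frobenius eigenvalues on $T^-$ are not roots of unity. $\square$

### 4.3. THE QUADRATIC TERMS

For a large place $w$, let $V_w\subset V$ consist of the characters $\chi\in V(w)$ such that:

- $\chi$ is split at all other places of $S\cup D$;
- all of $\Gamma$ lifts along $\chi$;
- $\theta^{[1]}(\chi)=0$ for every entry $\theta$ of the matrices $N_0$, for all $j\le J$.

The image of $V_w$ in $Z_w^\vee$ has codimension $O(t^2)$. For $w\neq w_0$ and $g\otimes\sigma\in\Gamma\otimes W_w$, define a bilinear form on $V_w\times V_{w_0}$ by
$$\rho_w(g\otimes\sigma)(\chi_1,\chi_2)=[\chi_1,g'_w(\sigma))_w ,$$
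where $g'_w$ comes from a lift of $g$ along $\chi_2$. Two lifts differ by an element of $\Gamma$, and $\chi_1\cup\Gamma=0$. So $\rho_w$ is well defined, and it extends linearly to $\Gamma\otimes W_w$. It is an analogue of the Rédei symbol. By (D3),
$$\operatorname{rank}\rho_w(\Xi)\ge r-O(t^2)\qquad\text{for }0\ne\Xi\in\Gamma^w\otimes W_w.\tag{7}$$

We identify $H^1(\bar C)$ with the kernel of $\bar N$.

**Proposition 4.3.1.** *For $x,y\in H^1(\bar C)$, the restriction of $\mathfrak b_0(x,y)^{[2]}$ to $V_w\times V_{w_0}$ is*
$$\rho_w\bigl(g(x)\otimes\tau_w(y)+g(y)\otimes\tau_w(x)\bigr).$$

**Proof.** Fix $(\chi_1,\chi_2)$. Put $E=\mathbf F_2[\varepsilon_1,\varepsilon_2]/(\varepsilon_1^2,\varepsilon_2^2)$ and $E'=E/(\varepsilon_1\varepsilon_2)$. Map $R$ to $E$ by $u\mapsto0$ and $\gamma\mapsto\prod_i(1+\varepsilon_i\chi_i(\gamma))$. The value $\beta(x,y)$ which we want is the coefficient of $\varepsilon_1\varepsilon_2$ in the image of $\mathfrak b(x,y)$. By the definition of the spaces $V_w$, the matrix $N$ is constant over $E'$. So $\beta$ is symmetric, by (6).

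Let $\bar C_!$ be the fibre of $\bar C\to\bigoplus_S\bar U_s$. The conditions at $S$ are constant over $E$, so cocycles for them extend canonically from $E'$ to $E$. The obstruction to extending a lift $\tilde y\in H^1(C\otimes E')$ of $y$ is therefore a well-defined class $o(\tilde y)\in H^2(\bar C_!)$.

On $\bar C\times\bar C_!$ the pairing $p$ is the usual cup product. Since $\pi$ is constant, we get
$$\beta(x,y)=\langle x,o(\tilde y)\rangle .$$
This holds for every lift $\tilde y$, since two lifts differ by $\varepsilon_1y_1+\varepsilon_2y_2$ with $y_i\in\ker\bar N$.

First let $x=e_v(\sigma)$, with $v\in D^*$. Then $\beta(x,y)$ is the local pairing of $\sigma$ with the component of $o(\tilde y)$ in $H^2(k_v,M)$. If $v\ne w$, both characters are trivial at $v$, and this component is zero. If $v=w$, only $\chi_2$ is trivial, and
$$\beta(e_w(\sigma),y)=[\chi_1,y'_w(\sigma))_w,\tag{8}$$
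where $y_w+\varepsilon_2y'_w$ is the component at $w$ of a lift along $\chi_2$. A class $e_{v}(\sigma')$ has the lift $e_{v}(\sigma'\otimes1)$, for which $y'_w=0$. Thus $\beta$ vanishes on pairs of boundary classes.

Next let $y\in H^1(\bar C^+)$. The image of $\tilde y$ in $H^1(C^-\otimes E')$ has the form $\varepsilon_1a_1+\varepsilon_2a_2$. The global class of $a_i$ lies in $\Psi_s$ at $S$, so it vanishes by (D4). Hence $a_i$ is a boundary class. After subtracting these classes, we may assume that $\tilde y$ comes from $C^+\otimes E'$. Formula (8) now gives
$$\beta(e_w(\sigma),y)=\rho_w(g(y)\otimes\sigma)(\chi_1,\chi_2).$$
Moreover $o(\tilde y)$ comes from the cohomology of $M$ with compact support along $S$. Its pairing with $x$ depends only on the image of $x$ in $H^1(\bar C^-)$. So $\beta$ vanishes on $H^1(\bar C^+)\times H^1(\bar C^+)$.

The proposition follows by bilinearity and symmetry. $\square$

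For large $w\in D^*$, let $\mathcal E_w$ be the set of $\Xi\in\Gamma\otimes W_w$ such that either $\operatorname{rank}\rho_w(\Xi)<r/3$, or $\Xi$ has trivial image in $Z_w$. By (7) and (D2), it has at most two elements in each coset of $\Gamma^w\otimes W_w$. Hence $|\mathcal E_w|=O(1)$.

Let $\mathcal E\subset\Gamma$ be the set of all contractions $(1\otimes f)\Xi$, with $\Xi\in\mathcal E_w$ and $f\in W_w^\vee$, for all such $w$. It contains 0 and has $O(t)$ elements.

**Definition 4.3.2.** An element of $\Gamma$ is *generic* if it does not lie in $\mathcal E+\mathcal E$. A class $x\in H^1(\bar C)$ is *rich* if $g(x)$ is generic and $\tau_w(x)\ne0$ for some large $w$.

Neither notion depends on $\chi$.

**Corollary 4.3.3.** *Suppose that $x$ is rich and that $\operatorname{rank}\mathfrak b_0(y,x)^{[2]}<r/3$. Then, for some $c\in\mathbf F_2$, the class $y+cx$ has $\tau_w=0$ at all large places, and $g(y+cx)\in\mathcal E$.*

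**Proof.** For each large $w\in D^*$, the tensor in Proposition 4.3.1 lies in $\mathcal E_w$. If $\tau_w(y)$ were not a multiple of $\tau_w(x)$, one of its contractions would be $g(x)$. So $\tau_w(y)=c_w\tau_w(x)$, and $g(y)+c_wg(x)\in\mathcal E$ whenever $\tau_w(x)\ne0$. Since $g(x)\notin\mathcal E+\mathcal E$, the value of $c_w$ is the same at all these places. $\square$

## 5. Lifting modulo 4

For $m\ge1$, let $K_j(m)=K_j(m,\chi)\subset H^1(\bar C_j)$ consist of the reductions of the vectors $x\in\mathbf Z_2^a$ with $N_0(\chi)x\equiv0\pmod{2^m}$. Its dimension is the number of exponents at least $m$ in the Smith form of $N_0(\chi)$. Here kernel vectors count as having infinite exponent.

**Lemma 5.1.** *Let $x\in K_j(2)$.*

1. *We have $\lambda_w(x_w,\sigma)=0$ for all $w\in D$ and $\sigma\in W_w$.*
2. *There is $\psi\in H^1(Y,W)$ with $\psi_s\in\Psi_s$ for $s\in S$ and $\psi_w=\delta_w\tau_w(x)$ for $w\in D$. Here $\tau_{w_0}=0$.*
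3. *Suppose that $x+\nu y$ lifts to a cocycle of $C\otimes B_0$, where $G$ acts on $B_0$ through $\chi$. Then there is also $\psi'\in H^1(Y,W)$ with $\psi'_s\in\Psi_s$ and $\psi'_w=\delta_w\tau_w(y)+\tau_w(x)\deg$.*

**Proof.** The class $x_w$ lifts modulo 4. The connecting map for $T^+/4$ is adjoint to $\delta_w$, which gives (1).

The image of $x$ in $H^1(\bar C^-)$ is represented by the local 0-cochains $\tau_w(x)$. Lift these modulo 4. Their coboundaries are then $2\delta_w\tau_w(x)$. A cocycle lifting $x$ must cancel them by means of a global class $2\psi$. At $s$ this class comes from $U_s$, so $\psi_s\in\Psi_s$. This proves (2).

Over $B_0$ the connecting map is $\delta_w+\nu\deg$. The coefficient of $\nu$ in the same calculation gives (3). $\square$

By reciprocity, (2) implies that the linear form
$$g'\longmapsto\sum_w\lambda_w(g',\tau_w(x))\tag{9}$$
on $\Gamma$ lies in a set of $O(1)$ forms which does not depend on $\chi$. In case (3), the same is true of
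$$g'\longmapsto\sum_w\lambda_w(g',\tau_w(y))+\sum_w\deg w\cdot\operatorname{ord}_wg'(\tau_w(x)).\tag{10}$$

For $x\in\mathbf Z_2^a$ put
$$\vartheta(x)=\mathfrak b'(x,x)+\eta_0(N_0x,N'x)\in\mathbf Z_2[G].$$
The form $\vartheta(x)^{[2]}$ depends only on $x$ modulo 2. Nothing else about it will be needed.

**Proposition 5.2.** *Let $\epsilon>0$, and let $J$ be large in terms of $\epsilon$. There is a constant $b$ such that, for large $n$, all $\chi$ with $\xi$ admissible, apart from at most $\epsilon|V|$ of them, have the following properties for every $j\le J$ and every non-zero $x\in K_j(2)$.*

- **(R1)** *Either $\tau(x)=0$, or $\tau_w(x)\neq0$ for some large $w$.*
- **(R2)** *If $\tau(x)=0$ or $j=0$, then $g(x)$ is generic.*
- **(R3)** *If $j=J$, then $\tau(x)\neq0$.*
- **(R4)** *$\dim K_j(2)\le b$.*
- **(R5)** *If $x$ is rich and $y$ is as in Lemma 5.1(3), then $(\mathfrak b_0(y,x)+\vartheta(x))^{[2]}$ has rank at least $r/6$.*

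We call such characters $\chi$ *regular*.

**Proof.** Fix ramified components $\xi_w$ at the small places, satisfying (D4). The components at the large places of $D^*$ remain independent and uniform. We will use repeatedly that $t_0=o(t_1)$ and $\log t=o(t_1)$.

**Step 1.** Suppose that $\tau(x)$ vanishes at the large places. Then the class $\psi$ of Lemma 5.1(2) is zero, by (D4). Since $\xi$ is ramified at the small places, $\delta_w$ is injective there. So $\tau(x)=0$, which proves (R1).

**Step 2.** Consider the classes with $\tau(x)=0$. By (4) and Lemma 5.1(1), $g=g(x)$ satisfies $\lambda_w(g,\cdot)=0$ for all $w$.

If $g\ne0$ and $w$ is split, then some $g(\sigma)$ is non-trivial in $Z_w$. This follows from (D2) if $g\in\Gamma^w$, and from the valuation otherwise. By (3), the conditions therefore hold with probability at most $2^{-t_1}$. There are $O(t^2)$ non-generic $g$, so with probability $1-o(1)$ none of them occurs.

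For generic $g$, the map $\sigma\mapsto g(\sigma)\in Z_w$ is injective at every large $w\in D^*$. The conditions at these places have probability exactly $\prod|W_w|^{-1}$.

Let $s$ be as in Lemma 4.1.1(3). The conditions at the small places, together with the condition $g_s\in H_J$, are linearly independent on $\Gamma$. Indeed, by Poitou–Tate, a relation among them would give a class $\psi$ forbidden by (D4).

By (2), the expected number of generic $g$ which occur is therefore $O(1)$. For $j=J$ we must also have $g_s\in H_J$, and the expected number is
$$O\bigl([H^1(k_s,M):H_J]^{-1}\bigr).$$
These two constants do not depend on $J$. Lemma 4.1.1(3) now gives (R3), outside a set of probability $\epsilon/3$, if $J$ is large.

**Step 3.** Fix a class $x=(g,\tau)$ with $\tau_{w_1}\ne0$ for some large $w_1$. As $\xi_{w_1}$ varies, the restriction of (9) to $\Gamma^{w_1}$ is uniformly distributed, by (D2).

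Let $h(g,\tau)$ be the number of split places $w$ at which $(g+\kappa_j\tau_w)(\sigma)$ is non-trivial in $Z_w$ for some $\sigma$. At each of them, the condition of Lemma 5.1(1) has probability at most $1/2$. Hence
$$\mathbf P\bigl(x\in K_j(2)\bigr)\ll|\Gamma|^{-1}2^{-h(g,\tau)}.\tag{11}$$

The condition on (9) involves only $\tau$. By (2), the expected number of $\tau$ which satisfy it is $O(1)$. Together with Step 2 and Markov's inequality, this gives (R4) outside a set of probability $\epsilon/3$, for a suitable $b$.

Suppose that $j=0$ or $g\ne0$. At a split place, at least half of the values of $\tau_w$ contribute to $h$. For $j=0$ this is because $\kappa\ne0$ and, by Remark 1, §1.1, its evaluations cannot all be trivial in $Z_w$ at a large place. For $j>0$ it was seen in Step 2. Therefore
$$\sum_\tau2^{-h(g,\tau)}\ll|\Gamma|\,(3/4)^{t_1}.\tag{12}$$
Summing (11) over the $O(t^2)$ non-generic $g$, for $j=0$, completes the proof of (R2).

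**Step 4.** Fix a rich $x=(g,\tau)$. Consider the $y\in H^1(\bar C)$ for which the rank in (R5) is less than $r/6$. This set does not depend on $\chi$, and Corollary 4.3.3 applies to the difference of any two of its elements. So $\tau'=\tau(y)$ takes at most $2^{O(t_0)}$ values on it. We bound the probability that some such pair $(x,\tau')$ satisfies the conclusions of Lemma 5.1.

Suppose first that $\tau$ and $\tau'$ are linearly independent on the large places. They are then independent on a set of at most two large places. By (D2), varying $\xi$ at those places shows that the conditions on (9) and (10) have joint probability $O(|\Gamma|^{-2})$. The other split places contribute a factor $O(2^{-h(g,\tau)})$. By (12), the sum over $g$, $\tau$ and $\tau'$ is
$$\ll2^{O(t_0)}(3/4)^{t_1}=o(1).$$

Suppose next that $\tau'=c\tau$ on the large places. Subtract $c$ times (9) from (10). We find that the form
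$$g'\longmapsto\sum_w\deg w\cdot\operatorname{ord}_wg'(\tau_w)$$
lies in a fixed set of $O(2^{O(t_0)})$ forms. The valuation map has bounded cokernel, and the split places have odd degree. So the components of $\tau$ at the split places take only $O(2^{O(t_0)})$ values. This leaves $O(|\Gamma|\,2^{O(t_0)-t_1})$ possibilities for $\tau$. Each satisfies the condition on (9) with probability $O(|\Gamma|^{-1})$. The total is again $o(1)$, which proves (R5). $\square$

## 6. Proof of Theorem 3.1.1

Fix $\epsilon>0$, and take $J$ and $b$ from Proposition 5.2. Proportions in this section are relative to $|V|$. We shall apply Corollary 2.2 to the $O(t^2)$ entries of $N$, with $\varrho\ge r/6$ and with $\ell$ and $m$ bounded. Its error term is then $o(1)$, since $r$ grows faster than every power of $t$.

### 6.1. CHANGING $j$

**Lemma 6.1.1.** *Let $\chi$ be regular, and let $m\ge J+2$.*

1. *If $K_0(m)\ne0$, then $K_j(m-j)$ contains a rich class for some $j\le J$.*
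2. *For all $j\le J$, we have $\dim K_j(m-j)\ge\dim K_0(m)$ and $\dim K_0(m-j)\ge\dim K_j(m)$.*

**Proof.** (1) Start with a cocycle $x_0$ modulo $2^m$ whose reduction $\bar x_0$ is non-zero. By (R2), $g(\bar x_0)$ is generic.

Suppose that $j<J$, and that we have a cocycle $x_j$ of $C_j$ modulo $2^{m-j}$ with $g(\bar x_j)=g(\bar x_0)$ and $\tau(\bar x_j)=0$. Since $\mathsf F$ kills $M$, the class $\mathsf F\bar x_j$ has $g=0$ and $\tau=0$. It is zero by Lemma 4.1.2. So $\mathsf Fx_j=2x_{j+1}$ for a cocycle $x_{j+1}$ modulo $2^{m-j-1}$. From $\mathsf{VF}=2$ we get $\mathsf Vx_{j+1}\equiv x_j$, and hence $g(\bar x_{j+1})=g(\bar x_j)$.

By (R3), we reach a class with $\tau(\bar x_j)\ne0$ for some $j\le J$. By (R1) it is rich.

(2) The maps $\mathsf F^j$ and $\mathsf V^j$ between the groups of cocycles modulo $2^m$ have kernels killed by $2^j$. $\square$

### 6.2. KERNELS OF RANK TWO

**Proposition 6.2.1.** *There is a constant $m_1$ such that, for large $n$, the regular $\chi$ with $\dim K_0(m_1)\ge2$ have proportion at most $3\epsilon$.*

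**Proof.** Choose $c$ such that every cocycle of $Q/uQ$ modulo $2^i$ is congruent to an exact cocycle modulo $2^{i-c}$, for all $i\geq c$.

By (R4), the matrices $N_0(\chi)$, for $j\le J$, have at most $b(J+1)$ exponents greater than 1 in all. Consider sufficiently many disjoint intervals $[m,4m)$, with $m\ge \max(c,2)$ and $(J+1)2^{-m}\le\epsilon$. For one of them, the regular $\chi$ having an exponent in the interval have proportion at most $\epsilon$. We discard these characters. The integer $m$ is bounded in terms of $\epsilon$, so we can fix a constant $m_1\ge4m+J$.

By Lemma 6.1.1, each remaining $\chi$ with $\dim K_0(m_1)\ge2$ belongs to one of the sets
$$\mathcal B_j=\{\chi\text{ regular}:\ K_j(m)=K_j(4m)\text{ has dimension}\ge2\text{ and contains a rich class}\}.$$

Form cells using $N_0$ modulo $2^{2m}$. In a cell which meets $\mathcal B_j$, choose $\chi_1\in\mathcal B_j$. Choose vectors $x_1,y_1$ killed by $N_0(\chi_1)$ modulo $2^{4m}$, independent modulo 2, with $\bar y_1$ rich. Put $\theta=\mathfrak b_0(x_1,y_1)$. By Corollary 4.3.3, (R1) and (R2), we have $\operatorname{rank}\theta^{[2]}\ge r/3$.

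Let $\chi\in\mathcal B_j$ lie in the same cell. Then $N_0(\chi)$ kills $x_1$ and $y_1$ modulo $2^{2m}$, and has no exponent in $[m,4m)$. So there are $\delta,\delta'\equiv0\pmod{2^m}$ such that $x=x_1+\delta$ and $y=y_1+\delta'$ are killed modulo $2^{4m}$. At $\chi$ we have
$$\mathfrak b_0(x_1,y_1)=\mathfrak b_0(x_1,y)-\mathfrak b_0(x,\delta')+\mathfrak b_0(\delta,\delta').$$

The first term is divisible by $2^{4m}$. The second is divisible by $2^{4m-c}$, by (5), because $\pi x$ and $\pi\delta'=\pi y-\pi y_1$ are cocycles modulo $2^{4m}$. The third is divisible by $2^{3m}$, because $N_0(\chi)\delta'\equiv0\pmod{2^{2m}}$.

Thus $\theta(\chi)\equiv0\pmod{2^{3m}}$. By Corollary 2.2, $\mathcal B_j$ has proportion at most $2^{-m}+o(1)$. $\square$

### 6.3. JORDAN BLOCKS

Fix $m\ge m_1+J$ with $(J+1)2^{-m}\le\epsilon$.

**Proposition 6.3.1.** *For large $n$, the regular $\chi$ with $\dim K_0(m_1)\le1$ and $r_{\rm an}(A^\xi)\ge2$ have proportion at most $2\epsilon$.*

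**Proof.** For such a $\chi$, Lemma 6.1.1(2) gives $\dim K_j(m)\le1$ for all $j$. By Lemma 4.2.2, $N_0(\chi)$ then has a kernel of rank one, and its other exponents are less than $m$. Moreover, for a generator $x$ of the kernel, the equation
$$N_0(\chi)z=-N'(\chi)x\tag{13}$$
has a solution over $\mathbf Q_2$. By Lemma 6.1.1(1), applied with $m+J$, the reduction $\bar x$ is rich for some $j$. Let $\mathcal B_j$ be the set of our characters for which this happens at a given $j$.

Form cells using $N_0$ and $N'$ modulo $2^{5m}$. In a cell which meets $\mathcal B_j$, choose $\chi_1\in\mathcal B_j$ and corresponding vectors $x_1,z_1$. We take $z_1$ in the rational span of a direct complement of $\mathbf Z_2x_1$. Then $2^mz_1$ is integral. Let $i\ge1$ be minimal such that $y=2^iz_1$ is integral, and put
$$\theta=\mathfrak b_0(y,x_1)+2^{i-1}\vartheta(x_1).$$

We claim that $\operatorname{rank}\theta^{[2]}\ge r/6$. If $i=1$, then (13) says that $x_1+\nu y$ is a cocycle for $u=2\nu$, and (R5) applies. If $i\ge2$, then $\bar y$ lies in $K_j(2,\chi_1)$ and is independent of $\bar x_1$. In this case $\theta\equiv\mathfrak b_0(y,x_1)\pmod2$, and the claim follows from Corollary 4.3.3, (R1) and (R2).

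Now let $\chi\in\mathcal B_j$ lie in the same cell. The bound on the exponents gives a generator $x\equiv x_1\pmod{2^{4m}}$ of the kernel of $N_0(\chi)$. The vector $N_0(\chi)z_1+N'(\chi)x$ is divisible by $2^{4m}$, and by (13) it lies in the rational image of $N_0(\chi)$. So (13) has a solution $z\equiv z_1\pmod{2^{3m}}$.

Put $c_1=x_1+uz_1$, $c=x+uz$ and $\delta=c-c_1$. Then $N(\chi)c=0$, and $\pi c$ and $\pi\delta$ are cocycles of $Q[1/2]$. By (5), at $\chi$,
$$\mathfrak b(c_1,c_1)=\mathfrak b(c_1,c)-\mathfrak b(c,\delta)+\mathfrak b(\delta,\delta)=\mathfrak b(\delta,\delta)\equiv0\pmod{2^{6m}}.$$

The coefficient of $u$ on the left is $\mathfrak b'(x_1,x_1)+\mathfrak b_0(z_1,x_1)-\mathfrak b_0(x_1,z_1)$. By (6), it equals
$$\mathfrak b'(x_1,x_1)+2\mathfrak b_0(z_1,x_1)-\eta_0(N_0x_1,N_0z_1)-\omega_0(\pi x_1,\pi z_1).$$
The last term does not depend on $\chi$. On the cell, $N_0x_1\equiv0\pmod{2^{5m}}$ and $N_0z_1\equiv-N'x_1\pmod{2^{4m}}$. Hence $\vartheta(x_1)+2\mathfrak b_0(z_1,x_1)$ is constant modulo $2^{6m}$ on the part of $\mathcal B_j$ in the cell.

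Multiplying by $2^{i-1}$, we see that the same holds for $\theta$. By Corollary 2.2, $\mathcal B_j$ has proportion at most $2^{-m}+o(1)$. $\square$

**Proof of Theorem 3.1.1.** By Lemmas 3.2.1 and 3.3.1, we need only consider divisors $D$ satisfying (D1)–(D3) and admissible characters $\xi$. In each coset of $V$, Propositions 5.2, 6.2.1 and 6.3.1 show that those with $r_{\rm an}(A^\xi)\ge2$ have proportion at most $6\epsilon$ for large $n$. The estimates are uniform in $D$ and in the coset, and $\epsilon$ is arbitrary. $\square$

## Appendix

We complete the proofs of Theorem 1.2.1 and Corollary 1.2.2. The use of the explicit formula below is classical; see [6] and [8].

**Lemma A.1.** *Let $\mathfrak a$ be an effective divisor prime to $\mathfrak m$ which is not twice a divisor. If $\deg\mathfrak m>\deg\mathfrak a+2g_X-2$, then*
$$\sum_{\chi\in V(\mathfrak m)}(-1)^{\chi(\mathfrak a)}=0.$$

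**Proof.** Otherwise $\mathfrak a$ is divisible by 2 in the ray class group modulo $2\mathfrak m$. There is then a function $g\equiv1$ modulo $2\mathfrak m$ whose divisor is congruent to $\mathfrak a$ modulo 2. The form $dg/g$ is non-zero, vanishes along $\mathfrak m$, and has poles bounded by $\mathfrak a$. This contradicts the inequality. $\square$

**Lemma A.2.** *We have $\sum_{\chi\in\mathcal F(n)}r_{\rm an}(A^\chi)^2\ll q^{2n}$.*

**Proof.** Let $\chi$ have conductor $2\mathfrak m$, with $\deg\mathfrak m=n$. The function $L(A^\chi,s)$ is a polynomial in $q^{-s}$ of degree $O(n)$, and satisfies the Riemann hypothesis. Sum the Fejér kernel of order $\lfloor n/3\rfloor$ over its zeros.

The kernel is non-negative. In the explicit formula, proper prime powers and the places dividing $\mathfrak m$ or the conductor of $A$ contribute $O(n)$. We obtain
$$n\,r_{\rm an}(A^\chi)\ll n+\Bigl|\sum_{\deg v<n/3}c_v(-1)^{\chi(v)}\Bigr|,$$
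where $v$ runs over the remaining places. The coefficients $c_v$ do not depend on $\chi$, and $c_v\ll\deg v\cdot q^{-\deg v/2}$.

By Lemma A.1, for large $n$ the mean square of the last sum over $V(\mathfrak m)$ is $\sum|c_v|^2\ll n^2$. Summing over $\mathfrak m$ gives the lemma. $\square$

**Proof of Theorem 1.2.1.** The summand in (1) vanishes unless $r_{\rm an}(A^\chi)\ge2$. By Theorem 3.1.1 this happens for $o(q^{2n})$ characters. Lemma A.2 and Cauchy–Schwarz give (1). $\square$

**Proof of Corollary 1.2.2.** Part (1) follows from Theorem 1.2.1 and §1.3(b), (c).

For (2), let $\mathfrak n$ be the conductor of $A$. There are $\gg q^{2n}$ characters in $\mathcal F(n)$ which are unramified at $\mathfrak n$. Since $-1=1$ in $k$, the root number of such a twist is $(-1)^{\chi(\mathfrak n)}$ times that of $A$.

By Lemma A.1 and Möbius inversion, the sum of $(-1)^{\chi(\mathfrak n)}$ over the characters of conductor exactly $2\mathfrak m$ is $O(1)$. Its sum over the whole family is therefore $O(q^n)$. So the two root numbers each have density $1/2$, and (2) follows from Theorem 1.2.1. $\square$
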